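\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remarks}[theorem]{Remarks}
\renewcommand{\labelenumi}{(\alph{enumi})}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Push}{Push}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cS}{\mathcal S}
\newcommand{\bs}{\mathbin{\natural}}
\newcommand{\ang}[1]{\langle #1\rangle}

\title{Small index subgroups of mapping class groups are congruence subgroups}
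\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Ivanov's congruence subgroup conjecture for all subgroups of index at most $2^{c_0g^2}$ in the mapping class group of a genus $g$ surface, where $c_0>0$ is an absolute constant. We also describe these subgroups: each one comes from a finite regular cover of the unit tangent bundle. The main tool is an exponential mixing estimate for simple loops.
\end{abstract}

\section{Introduction}

Let $\Sigma$ be either the closed oriented surface $\Sigma_g$ of genus $g$ or the surface $\Sigma_g^1$ with one boundary component, and let $\Mod(\Sigma)$ be its mapping class group. A characteristic subgroup $N\le\pi_1(\Sigma)$ of finite index gives a homomorphism
$$\Mod(\Sigma_g)\to\Out(\pi_1(\Sigma_g)/N)\qquad\text{or}\qquad\Mod(\Sigma_g^1)\to\Aut(\pi_1(\Sigma_g^1)/N).$$
A subgroup containing the kernel of such a homomorphism is a \emph{congruence subgroup}. Ivanov \cite{Iv} conjectured that every subgroup of finite index is a congruence subgroup. This is known in genus at most $2$ \cite{As,Bo1,HM} and open in higher genus. It holds for subgroups containing a term of the Johnson filtration \cite{Kl}, and it would follow from the residual finiteness of hyperbolic groups \cite{Wi}.

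The finite quotients of these groups have also been studied starting from the smallest. Kielak and Pierro \cite{KP} showed that the smallest nontrivial quotient of $\Mod(\Sigma_g)$, $g\ge3$, is $\Sp_{2g}(\FF_2)$. Kolay \cite{Ko} reproved this and treated braid groups. Tan \cite{Ta} treated surface braid groups, where 2-step nilpotent groups can be smaller than the expected symmetric group. For subgroups that need not be normal, Berrick, Gebhardt and Paris \cite{BGP} classified those of index at most $2^{g-1}(2^g+1)$. The proper ones are the stabilizers of spin structures.

Here we pass from index about $2^{2g}$ to index $2^{c_0g^2}$. The subgroups that appear are described using the unit tangent bundle $UT\Sigma$. Given a homomorphism $\Phi$ from $\pi_1(UT\Sigma_g^1)$ to a finite group, let $K(\Phi)\le\widetilde K(\Phi)$ be the stabilizers in $\Mod(\Sigma_g^1)$ of $\Phi$ and of $\ker\Phi$. Examples include the stabilizers of regular covers of the surface and of $r$-spin structures.

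\begin{theorem}[Subgroups of small index]\label{main}
There is a constant $c_0>0$ such that the following hold for every $g\ge3$.
\begin{enumerate}
\item Every subgroup of index at most $2^{c_0g^2}$ in $\Mod(\Sigma_g)$ or $\Mod(\Sigma_g^1)$ is a congruence subgroup.
\item If $H\le\Mod(\Sigma_g^1)$ has index $n\le2^{c_0g^2}$, then there are a group $G$ of order at most $n^{2/g}$ and a surjection $\Phi:\pi_1(UT\Sigma_g^1)\to G$ with
$$[K(\Phi),K(\Phi)]\ \le\ H\ \le\ \widetilde K(\Phi).$$
\end{enumerate}
\end{theorem}

Since $\widetilde K(\Phi)/K(\Phi)$ embeds in $\Aut(G)$, part (b) determines $H$ from $\Phi$ up to automorphisms of $G$ and an abelian quotient of $K(\Phi)$. Subgroups of $\Mod(\Sigma_g)$ are described by pulling them back to $\Mod(\Sigma_g^1)$.

Along the way we obtain the following result. The pigeonhole argument of Dunfield and Thurston \cite{DT}, on which the stability theorem of \cite{Pu} also rests, gives the same conclusion when $g$ is linear in $|G|$.

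\begin{theorem}[Logarithmic stable range]\label{log}
There is a constant $C$ such that if $G$ is finite and $g\ge C(1+\log_2|G|)$, then every homomorphism $\pi_1(\Sigma_g^1)\to G$ is trivial on some subsurface of genus one.
\end{theorem}

\begin{remarks}[The range]
\begin{enumerate}
\item The constant $c_0$ is very small, so Theorem \ref{main} has content only in large genus. The full conjecture is not settled here in any genus.
\item The exponent $g^2$ is the limit of the method. We show that $H$ contains some $T_cT_{c'}^{-1}$, where $c,c'$ are disjoint curves with connected complement. The level $2$ subgroup, of index less than $2^{2g^2+g}$, contains no such element. The quotient $H_1(\Sigma_g^1;\FF_2)$ shows that Theorem \ref{log} is sharp up to the constant.
\item The abelian quotient in Theorem \ref{main}(b) cannot be omitted, since $r$-spin mapping class groups can have nontrivial abelianization \cite{RW}.
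\end{enumerate}
\end{remarks}

\paragraph{Proof method.}
Nonseparating simple loops on different handles multiply to a nonseparating simple loop, and all such loops are equivalent under the mapping class group. From these two facts we deduce that simple loops mix exponentially fast in the genus. Combined with a commutator argument modelled on Bochert's bound for primitive groups \cite[\S3.3]{DM}, this shows that $T_cT_{c'}^{-1}$ has many fixed points in any small action. A second use of mixing produces a disk-pushing subgroup that acts on some orbit through a small group $G$. This action is the homomorphism $\Phi$.

It remains to show that finite abelian quotients of $K(\Phi)$ are congruence quotients. We extend such a quotient to higher genus, which reduces the question to a character of order dividing $24$ of the framed mapping class group. We then compute this character from the second Johnson homomorphism.

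Several ingredients come from elsewhere. The averaging in Section \ref{sec:mix} starts from a de Finetti type argument (compare \cite{GK}) and uses the random subproducts of \cite{BLS}. Proposition \ref{stab} adapts the method of Putman \cite{Pu}. The use of pushing maps in Proposition \ref{cong} is in the spirit of \cite{As,Kl}. Lemma \ref{J3} was suggested by Morita's formula for the Casson invariant \cite{Mo} and by Randal-Williams's computation of the stable abelianization $\ZZ/24$ of the framed mapping class group \cite{RW}.

Section \ref{sec:prelim} fixes notation and Section \ref{sec:mix} proves the mixing estimate. Section \ref{sec:stab} studies the groups $K(\Phi)$ and proves Theorem \ref{log}. Theorem \ref{main} is proved in Section \ref{sec:proof}.

\section{Pushing maps and simple loops}\label{sec:prelim}

This section collects the elementary topology that we need; see \cite{FM} for background. Unless stated otherwise, surfaces have one boundary component and curves are simple and closed.

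For a surface $S$ put $\Gamma_S=\Mod(S)$ and $\Pi_S=\pi_1(UTS)$, based at a vector on the boundary. The counterclockwise fiber $z\in\Pi_S$ is central and fixed by $\Gamma_S$. An oriented curve $c$ has a tangent lift $\hat c$, which is a conjugacy class in $\Pi_S$. The twist $T_c$ acts on a loop by inserting $\hat c^{\pm1}$ at each crossing with $c$. So $T_c$ acts trivially modulo $\hat c$, and if $w$ crosses $c$ exactly once then $T_c(w)w^{-1}$ is conjugate to $\hat c^{\pm1}$.

We write $S_1\bs S_2$ for the boundary connected sum with $S_1$ on the left, and regard $\Pi_{S_i}$ and $\Gamma_{S_i}$ as subgroups of the corresponding groups of the sum. The group $\Gamma_{S_1}$ commutes with $\Gamma_{S_2}$ and fixes $\Pi_{S_2}$ pointwise. A \emph{handle} is a summand of genus one, identified with a fixed model. The model carries two curves $a,b$ meeting once, with $a$ oriented.

\begin{construction}[Pushing a foot of a handle]\label{push}
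Let $\Sigma$ be the sum, in either order, of a surface $S$ and a handle $Y$. Let $Z\subset\Sigma$ be the union of $S$, an annulus around $a$, and a band that misses $b$ and joins $S$ to the right side of the annulus. Capping the left side of the annulus with a disk turns $Z$ into a copy of $S$. The kernel of the induced map $\Pi_Z\to\Pi_S$ is normally generated by $\hat az^{-1}$. The Birman exact sequence for this disk splits:
$$\Mod(Z)=P\rtimes\Gamma_S,\qquad \Push:\Pi_S\xrightarrow{\ \cong\ }P .$$
We have $\Push(z)=T_a^{\pm1}$. A tangent lift of a nonseparating curve $\gamma\subset S$, based using an embedded arc, is sent to $(T_{\gamma'}T_\gamma^{-1})^{\pm1}$. Here $\gamma'$ is the corresponding band sum of $\gamma$ and $a$, and it meets $b$ once. We will use three consequences.
\begin{enumerate}
\item Modulo $\hat az^{-1}$, the map $\Push(p)$ fixes $\Pi_S$ and multiplies a suitable based lift of $b$ by $p^{\pm1}$.
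\item If a curve $b'$ meets $Z$ in the same arc as $b$, then $T_{\gamma'}T_\gamma^{-1}T_a^{-1}$ takes $b'$ to a band sum of $b'$ and $\gamma$. This curve is disjoint from $b'$.
\item The element $p=T_\gamma T_{\gamma'}^{-1}$ satisfies $p(b)=T_{\gamma'}^{-1}(b)=T_b(\gamma')$. Hence $\ang{P,T_b}$ contains every $T_{\gamma'}$ and every $T_\gamma$, and so equals $\Gamma_\Sigma$.
\end{enumerate}
The construction also applies with $a$ and $b$ interchanged.
\end{construction}

\begin{definition}[Simple elements]
Take an embedded nonseparating arc in $S$ that leaves the boundary just left of the basepoint and returns just right of it. Lift it to $UTS$ by its tangent vectors. Close up the lift by the half turn that the arc would make if it continued to the right and left the boundary again. The resulting elements of $\Pi_S$ are called \emph{simple}, and they form a set $\cS(S)$.
\end{definition}

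\begin{lemma}[Properties of simple elements]\label{simple}
\begin{enumerate}
\item For fixed $r$, the tuples in $\cS(S_1)\times\dots\times\cS(S_r)$, taken over all decompositions $S=S_1\bs\cdots\bs S_r$, form one $\Gamma_S$-orbit.
\item If $\alpha\in\cS(S_1)$ and $\alpha'\in\cS(S_2)$, then $\alpha\alpha'$ and $\alpha'^{-1}\alpha\alpha'$ lie in $\cS(S_1\bs S_2)$.
\item If $\alpha$ is simple, then one of $\alpha z^{\pm1}$ is a tangent lift of a nonseparating curve.
\item For a handle $Y$, the group $\Pi_Y$ is generated by three elements of $\cS(Y)$.
\item There are three probability measures on $\cS(S)\cup\{1\}$ such that every proper subgroup of $\Pi_S$ has mass at most $1/2$ for one of them.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the change of coordinates principle. The half turn was chosen so that $\alpha\alpha'$ is the lift of the concatenated arc. A twist about the curve parallel to that arc takes $\alpha$ to $(\alpha\alpha')^{-1}\alpha(\alpha\alpha')$. This gives (b). Closing the arc by the opposite half turn gives (c).

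For (d), take simple $\alpha,\beta$ along $a,b$. Then $\Pi_Y=\ang{\alpha,\beta}\times\ang z$. By (c), the homology class of $T_b(\alpha)$ is $\alpha\pm\beta\pm z$. So $\alpha,\beta,T_b(\alpha)$ generate.

For (e), write $S$ as a sum of handles and choose three generators for each. For $i=1,2,3$, multiply from left to right the $i$th generators of a uniformly random set of handles. The product is simple or trivial. A proper subgroup omits some generator, say an $i$th one. Consider the first $i$th generator that it omits. Once all other choices are made, at most one of the two choices for this generator puts the product in the subgroup.
\end{proof}

\section{Mixing of simple loops}\label{sec:mix}

In this section $S$ has genus $h$, and $V$ is a real orthogonal representation of $\Pi_S\rtimes\Gamma_S$ with finite image. For a summand $R$, let $A_R$ be the operator obtained by averaging a simple element of $R$ over $\Gamma_R$. If $v$ is $\Gamma_R$-invariant, then $A_Rv$ is the orthogonal projection of $\alpha v$ to the $\Gamma_R$-invariant vectors, for any $\alpha\in\cS(R)$. It is therefore also the projection of any convex combination of such vectors $\alpha v$.

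Every argument below has a mirror image, obtained by interchanging left and right and inverting simple elements. This replaces $A_R$ by its adjoint $A_R^*$.

\begin{lemma}[One-sided mixing]\label{oneside}
Let $R=R_1\bs R_2$, where $R_2$ has genus at least $128k$. If $v$ is $\Gamma_R$-invariant and $w\in\cS(R_1)$, then
$$\|wA_{R_2}v-A_{R_2}v\|\le2^{1-k}\|v\|.$$
\end{lemma}

\begin{proof}
The number $d=\|\alpha v-v\|\le2\|v\|$ is the same for all $\alpha\in\cS(R)$. Choose simple elements $\alpha_1,\dots,\alpha_{128}$ in the last $128$ handles of $R$, from left to right. Let $R'$ be the sum of the other handles and let $w\in\cS(R')$. Put $\delta(p)=pv-v$.

By Lemma \ref{simple}(a),(b), there is a single number $\kappa$ with
$$\ang{\delta(\alpha_i),\delta(\alpha_j)}=\ang{\delta(w\alpha_i),\delta(\alpha_j)}=\kappa\qquad(i<j).$$
We also have $\ang{\delta(w\alpha_i),\delta(w\alpha_j)}=\kappa$, because both vectors have length $d$ and their distance is $\|\alpha_iv-\alpha_jv\|$. Put
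$$x=\frac1{64}\sum_{i\le64}\delta(\alpha_i),\qquad x'=\frac1{64}\sum_{i\le64}\delta(w\alpha_i),\qquad y=\frac1{64}\sum_{j>64}\delta(\alpha_j).$$
Each of these has squared length $\kappa+(d^2-\kappa)/64$, and $\ang{x,y}=\ang{x',y}=\kappa$. Since $|\kappa|\le d^2$, both $\|x-y\|$ and $\|x'-y\|$ are at most $d/4$. The vector $v_1=\frac1{64}\sum_{i\le64}\alpha_iv$ is $\Gamma_{R'}$-invariant, and
$$\|wv_1-v_1\|=\|x'-x\|\le d/2 .$$

Repeat this step $k$ times. By Lemma \ref{simple}(b), the result $v_k$ is a convex combination of vectors $\alpha v$ with $\alpha\in\cS(R_2)$. It satisfies $\|wv_k-v_k\|\le2^{-k}d$ for $w\in\cS(R_1)$. Now project to the $\Gamma_{R_2}$-invariant vectors; this projection commutes with $w$.
\end{proof}

For the rest of the section, write $S=S_1\bs S_2$ with summands of genus $\lfloor h/2\rfloor$ and $\lceil h/2\rceil$. Put $\rho=2^{-1/600}$, and assume that $h$ exceeds a sufficiently large absolute constant $h_0$.

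\begin{proposition}[Mixing]\label{mix}
Let $v$ be a $\Gamma_S$-invariant vector, let $v^\Pi$ be its projection to the $\Pi_S$-invariant vectors, and let $u=A_{S_2}v$. Then:
\begin{enumerate}
\item $\|wu-u\|\le\rho^h\|v\|$ for all $w\in\cS(S_1)\cup\cS(S_2)$;
\item $\ang{z^j\alpha v,v}\ge\|v^\Pi\|^2-\rho^h\|v\|^2$ for all $\alpha\in\cS(S)$ and $|j|\le2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume $\|v\|=1$ and put $\epsilon=2^{3-h/256}$. Let $R$ be a summand of genus at least $\lfloor h/2\rfloor$ and let $x$ be a $\Gamma_R$-invariant vector with $\|x\|\le1$. Write $\beta(x)=\ang{\alpha x,x}$ for $\alpha\in\cS(R)$. Take simple elements $\alpha_1,\alpha_2,\alpha_3$ in three handles of $R$, from left to right. For any word $p$ of length $\ell$ in $\alpha_1^{\pm1},\alpha_2^{\pm1}$ we have
\begin{equation}\label{word}
|\ang{p\alpha_3x,x}-\beta(x)|\le\ell\epsilon .
\end{equation}
Indeed, by Lemma \ref{simple}(a) we may assume that $\alpha_1,\alpha_2$ lie in the first two handles. We may then replace $\alpha_3x$ by $A_{R_2}x$, where $R_2$ is the sum of the other handles, and apply Lemma \ref{oneside}.

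Now let $\alpha_2,\alpha_3$ lie in the last two handles of $R$, and put $x'=(\alpha_2x+\alpha_3x)/2$. This vector is invariant under the mapping class group of the remaining handles. By \eqref{word},
$$\|x'\|^2\le\tfrac12\left(\|x\|^2+\beta(x)+\epsilon\right).$$
The number $\beta(x')$ is the mean of the four numbers $\ang{\alpha_i^{-1}\alpha_1\alpha_jx,x}$ with $i,j\in\{2,3\}$. The two with $i=j$ equal $\beta(x)$, by Lemma \ref{simple}(b). The other two are $\ang{\alpha_2^{-1}\alpha_1^{\pm1}\alpha_3x,x}$, to which \eqref{word} applies. Hence $|\beta(x')-\beta(x)|\le\epsilon$.

Start from $v$ and repeat this step $k$ times, using pairs of handles of $S_2$, where $h/4-1\le k\le h/2$. We obtain a convex combination of vectors $\alpha v$ with $\alpha\in\cS(S_2)$, of squared length at most $\beta(v)+k\epsilon+2^{1-k}$. Its projection is $u$, so
\begin{equation}\label{norm}
\|u\|^2\le\beta(v)+h\epsilon .
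\end{equation}
The mirror argument gives the same bound for $u^*=A_{S_1}^*v$. Also $\ang{u,u^*}=\ang{A_{S_1}A_{S_2}v,v}=\beta(v)$, by Lemma \ref{simple}(b). Therefore $\|u-u^*\|^2\le2h\epsilon$.

By Lemma \ref{oneside} and its mirror image, $\cS(S_1)$ moves $u$ by at most $\epsilon$, and $\cS(S_2)$ moves $u^*$ by at most $\epsilon$. Since $\epsilon+2\sqrt{2h\epsilon}\le\rho^h$, this proves (a).

By Lemma \ref{simple}(d), $z$ is a word of bounded length in $\cS(S_1)$. So $\ang{z^j\alpha v,v}=\ang{z^ju,v}=\beta(v)+O(\epsilon)$. The $\Pi_S$-invariant part of $u$ is $v^\Pi$, so $\|u\|\ge\|v^\Pi\|$. Part (b) now follows from \eqref{norm}.
\end{proof}

For a permutation $f$ of a finite set, let $\fix(f)$ be the proportion of points that it fixes. In permutation representations, approximate invariance can be improved to exact invariance.

\begin{corollary}[Orbits]\label{orbits}
Let $\Pi_S\rtimes\Gamma_S$ act on a finite set $O$ in which every $\Pi_S$-orbit has $k$ points. Let $\eta\ge\rho^{h/4}$, $\alpha\in\cS(S)$ and $|j|\le2$.
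\begin{enumerate}
\item If $\fix(z^j\alpha)\ge\eta$, then $k\le8/\eta$.
\item If $k\le1/\eta$, then $\fix(z^j\alpha)\ge1/(2k)$. Moreover, $\Pi_{S_2}y=\Pi_Sy$ for all but a proportion $\rho^{h/2}$ of the points $y\in O$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $V=\mathbb R^O\otimes\mathbb R^O$, with $\Pi_S$ acting on the first factor and $\Gamma_S$ acting on both. Take $v=|O|^{-1/2}\sum_y e_y\otimes e_y$. Then $\ang{pv,v}=\fix(p)$ and $\|v^\Pi\|^2=1/k$. So Proposition \ref{mix}(b) gives the first assertion of (b).

The vector $u_y=A_{S_2}e_y$ is a probability distribution supported on $\Pi_{S_2}y$. For $w\in\cS(S_1)\cup\cS(S_2)$, Proposition \ref{mix}(a) says that the mean of $\|wu_y-u_y\|^2$ over $y$ is at most $\rho^{2h}$. Choose $y\in O$ and $t\in[\eta/8,\eta/4]$ uniformly at random, and let $W=\{x:u_y(x)>t\}$.

At most $8/\eta$ points have $u_y(x)>\eta/8$. If $wW\ne W$, then $(wu_y)(x)\le t<u_y(x)$ for one of these points. By Cauchy--Schwarz, the probability that $wW\ne W$ is at most $(8/\eta)^{3/2}\rho^h$. Apply Lemma \ref{simple}(e) to the stabilizers of $W$ in $\Pi_{S_1}$ and $\Pi_{S_2}$. It shows that $W$ is $\Pi_S$-invariant except with probability
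$$12(8/\eta)^{3/2}\rho^h\le\rho^{h/2}.$$
An invariant $W$ is either empty or equal to $\Pi_Sy$.

In case (a), the mean of $u_y(z^{-j}y)$ is $\fix(z^j\alpha)\ge\eta$. So $W$ is nonempty with probability at least $\eta/2>\rho^{h/2}$, and hence $k\le8/\eta$. In case (b), $W$ is never empty, and it is always contained in $\Pi_{S_2}y$.
\end{proof}

\section{Stabilizers of markings}\label{sec:stab}

In this section we study the groups $K(\Phi)$ when the genus is large compared with $\log|G|$. The two results needed later are a criterion for a subgroup to contain $[K(\Phi),K(\Phi)]$, and the fact that such subgroups of finite index are congruence subgroups.

\begin{definition}
A \emph{marking} of $\Sigma$ is a homomorphism $\Phi:\Pi_\Sigma\to G$ to a finite group. A nonseparating curve $c$ is \emph{null} if $\Phi(\hat c)=1$. In that case $T_c$ lies in $K=K(\Phi)$. Put
$$D=D(\Phi)=\ang{T_cT_{c'}^{-1}:c,c'\text{ null}},\qquad L=K/D .$$
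The subgroup $D$ is normal in $K$, and all null twists have the same image $t\in L$, which is central. For a summand $S$ we write $K(S)$ and $L(S)$ for the groups of the restricted marking. A handle is \emph{good} if $\Phi(\hat a)=\Phi(z)$. It is \emph{standard} if, in addition, $b$ is null.
\end{definition}

Suppose that the handle $Y$ of Construction \ref{push} is good. Then $\Phi|_{\Pi_Z}$ factors through the capping map, so $\gamma'$ is null whenever $\gamma$ is. Precomposing $\Phi$ with elements of $P$ leaves $\Phi|_{\Pi_S}$ and $\Phi(\hat a)$ unchanged, and multiplies the value on $b$ by arbitrary elements of $\Phi(\Pi_S)$.

Fix a large absolute constant $C_1$ and put $m=\lceil C_1(1+\log_2|G|)\rceil$. The next lemma contains Theorem \ref{log} as the case $\Phi(z)=1$.

\begin{lemma}[Existence of standard handles]\label{handle}
Every marked surface $S$ of genus $h\ge m$ has a standard handle.
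\end{lemma}

\begin{proof}
We may assume that $\Phi$ is onto. Let $O$ be the set of pairs $(\Psi,x)$, with $\Psi$ in the $\Gamma_S$-orbit of $\Phi$ and $x\in G$. Let $p\in\Pi_S$ and $f\in\Gamma_S$ act by
$$p(\Psi,x)=(\Psi,\Psi(p)x),\qquad f(\Psi,x)=(\Psi f^{-1},x).$$
The $\Pi_S$-orbits have $|G|\le\rho^{-h/4}$ points. By Corollary \ref{orbits}(b), the first handle of $S$ is good for a proportion at least $1/(2|G|)$ of the $\Psi$. Also $\Psi(\Pi_{S_2})=G$ for all but a proportion $\rho^{h/2}<1/(2|G|)$. So some $\Psi$ has both properties. Pushing a foot of the first handle now makes that handle standard.
\end{proof}

We regard a \emph{framing} of $S$ as a homomorphism $\xi:\Pi_S\to\ZZ$ with $\xi(z)=1$. A nonseparating curve is \emph{admissible} if $\xi(\hat c)=0$. The function $q(c)=\xi(\hat c)+1$ on curves defines a quadratic form on $H_1(S;\FF_2)$. We use two published results.
\begin{itemize}
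\item[(F1)] In genus at least $2$, framings are classified up to $\Gamma_S$ by the Arf invariant of $q$ \cite[\S2]{RW}.
\item[(F2)] In genus at least $5$, the stabilizer of a framing is generated by twists about admissible curves. It suffices to use a family of admissible curves, meeting pairwise at most once, onto which $S$ deformation retracts and whose intersection graph is a tree containing $E_6$ \cite[Theorem B and its proof]{CS}.
\end{itemize}
On a sum of standard handles we have $\Phi=\Phi(z)^\xi$, where $\xi$ is the framing with $\xi(\hat a)=1$ and $\xi(\hat b)=0$ on each handle. Its Arf invariant is $0$, and its admissible curves are null. The half twist that swaps two adjacent standard handles preserves $\xi$, so it lies in $K$.

\begin{proposition}[Stability]\label{stab}
Let $\Sigma=S\bs Y$, where $Y$ is standard and $S$ has genus at least $5m$. Write $S=S_1\bs Y'$ with $Y'$ standard, and let $\sigma$ be the half twist taking $Y$ to $Y'$.
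\begin{enumerate}
\item The group $K$ is generated by $K(S)$ and $\sigma$. Every null curve is $K$-equivalent to one in $S$.
\item The map $L(S)\to L(\Sigma)$ is an isomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X_k$ be the simplicial complex of isotopy classes of parametrized genus $k$ subsurfaces of $\Sigma$ tethered to an interval of the boundary, with simplices given by disjointness. By \cite[Theorem D]{Pu}, it is $\frac{g-2k-1}{k+1}$-connected, where $g$ is the genus of $\Sigma$. Let $X\subset X_1$ be the full subcomplex on the standard handles. Choosing a standard handle inside each vertex of $X_m$ defines a simplicial map $\tau:X_m\to X$.

We claim that $X$ is simply connected. Each vertex of $X$ is adjacent to the image of $\tau$, so $X$ is connected. Given an edge loop, choose for each edge a vertex of $X_m$ that is disjoint from both its ends and tethered to their left. At a vertex $x$ of the loop, the two adjacent choices can be joined by a path in $X_m$ disjoint from $x$, by the connectivity theorem for the complement of $x$. The image of this path under $\tau$ lies in the link of $x$. So the loop is homotopic to the image of a loop in $X_m$, which is null-homotopic.

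Adjacent vertices of $X$ are related by a half twist in $K$, so $K$ is transitive on vertices. The vertices of a simplex are ordered by their tethers. Applying the same argument in complements shows that $K$ is transitive on edges and on triangles. The stabilizers of $Y$ and of $\{Y',Y\}$ are $K(S)$ and $K(S_1)$. Brown's theorem \cite{Br} now gives the presentation
$$K=\ang{K(S),\sigma\ \mid\ [\sigma,K(S_1)]=1,\ \ \sigma\sigma'\sigma=\sigma'\sigma\sigma'},$$
where $\sigma'\in K(S)$ takes $Y'$ to a standard handle preceding it. Every null curve is disjoint from a standard handle, by Lemma \ref{handle}. This proves (a).

We may assume that $S$ ends in five standard handles. By (F2), $\sigma'$ is a product of null twists in $S$, so it is central in $L(S)$. Hence the quotient map $K(S)\to L(S)$ extends to $K$ by $\sigma\mapsto\sigma'$. By (a), this extension sends every null twist to $t$, so it factors through $L(\Sigma)$. Thus $L(S)\to L(\Sigma)$ is injective. It is surjective because $\sigma$ is also a product of null twists.
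\end{proof}

\begin{lemma}[Pushing along the kernel]\label{kernel}
Let $\Sigma=S\bs Y$, where $Y$ is good and $S$ has genus at least $5m$. If $N=\ker(\Phi|_{\Pi_S})$, then $\Push(N)\le D$.
\end{lemma}

\begin{proof}
Let $N_0\le N$ be normally generated by the tangent lifts of the null curves of $S$. Pushing along such a lift gives $T_cT_{c'}^{-1}$, where $c$ and $c'$ both become isotopic to the given curve after capping. They are null, so $\Push(N_0)\le D$. It remains to show that $N=N_0$.

Write $S=S_1\bs Y'$, where $Y'$ is standard with curves $a',b'$. Then $\hat b'\in N_0$. Take a null curve in $S_1$. Its band sum with $a'$ is also null, and the pair of pants relation gives $\hat a'z^{-1}\in N_0$. So any $w\in N$ is congruent modulo $N_0$ to some $w_1\in\Pi_{S_1}$. Pushing a foot of $Y'$ along $w_1$ takes $b'$ to a curve whose lift is conjugate to $w^{\pm1}$ modulo $N_0$. This curve is null, so $w\in N_0$.
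\end{proof}

\begin{proposition}\label{abelian}
If $\Sigma$ has genus $g\ge5m$, then $L$ is abelian. That is, $[K,K]\le D$.
\end{proposition}

\begin{proof}
Assume that $\Phi$ is onto. We first show that $L(\Sigma)\to L(\Sigma\bs Y)$ is an isomorphism for every good handle $Y$. Choose $p\in P$ such that $Y$ is standard for $\Phi p$. Conjugation by $p$ identifies the groups $L$ of $\Phi p$ and of $\Phi$. For $f\in K(\Sigma)$, the element $f^{-1}pfp^{-1}$ is a push along an element of $\ker\Phi$, so it lies in $D(\Phi)$ by Lemma \ref{kernel}. The assertion therefore follows from Proposition \ref{stab}(b). By symmetry it also holds for $Y\bs\Sigma$.

Fix a framing $\xi$ and write $\Phi=\varphi\cdot\Phi(z)^\xi$ with $\varphi:\pi_1(\Sigma)\to G$. Let $\overline\Sigma$ be the mirror image of $\Sigma$, and extend $\varphi$ to $\Sigma\bs\overline\Sigma$ through the folding map. Double $2g$ arcs that cut $\Sigma$ into a disk. This gives $2g$ disjoint curves with connected complement on which $\varphi$ is trivial. Their halves in $\overline\Sigma$ form a basis of relative homology, so we can extend $\xi$ to take the value $1$ on each of them. We have now extended $\Phi$ so that it is onto on $\overline\Sigma$, and $\Sigma\bs\overline\Sigma$ is a sum of good handles.

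In the same way, extend $\Phi$ to $\Sigma\bs\overline\Sigma\bs\Sigma'$ so that it is onto on $\Sigma'$, and $\overline\Sigma\bs\Sigma'$ is a sum of good handles. By the first paragraph, $L(\Sigma)$ and $L(\Sigma')$ both map isomorphically to $L(\Sigma\bs\overline\Sigma\bs\Sigma')$. Their images commute.
\end{proof}

\begin{proposition}[Recognition]\label{recog}
Let $\Sigma=S\bs Y$, where $Y$ is standard and $S$ has genus at least $5m$. Let $N=\ker(\Phi|_{\Pi_S})$. If $H\le\Gamma_\Sigma$ contains $\Push(N)$ and $T_b\Push(N)T_b^{-1}$, then $D(\Phi)\le H$.
\end{proposition}

\begin{proof}
Let $\gamma\subset S$ be null and let $\gamma'$ be a band sum as in Construction \ref{push}. Then $H$ contains $p=T_\gamma T_{\gamma'}^{-1}$. By Construction \ref{push}(c), it also contains
$$T_bpT_b^{-1}=T_\gamma T_{p(b)}^{-1}=p\,(T_\gamma T_b^{-1})\,p^{-1}.$$
So $H$ contains the group $D_0$ generated by all the elements $T_\gamma T_{\gamma'}^{-1}$ and $T_\gamma T_b^{-1}$.

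The group $K(S)$ permutes these generators. The twist $T_b$ commutes with $T_\gamma T_b^{-1}$, and conjugates $T_\gamma T_{\gamma'}^{-1}$ in the same way as $T_bT_\gamma^{-1}\in D_0$ does. So $K(S)$ and $T_b$ both normalize $D_0$. The group $D_1=D_0\ang{T_b}$ contains every $T_\gamma$ and every $T_{\gamma'}$.

We may assume that $S$ ends in a sum $S_0$ of five standard handles. The $E_{10}$ configuration of admissible curves has Arf invariant $0$. By (F1), $S_0$ retracts onto such a configuration. Add to it the curve $b$ and a band sum $\gamma'$, where $\gamma$ is a leaf and the band avoids the other curves. The result is a tree as in (F2) for $S_0\bs Y$. Hence the half twist $\sigma$ lies in $D_1$.

By Proposition \ref{stab}(a), $D_0$ is normal in $K$, the twist $T_b$ is central in $K/D_0$, and every null twist is conjugate in $K$ to some $T_\gamma\in T_bD_0$. So all null twists agree modulo $D_0$, which means that $D\le D_0\le H$.
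\end{proof}

We turn to the congruence property. Write $\pi=\pi_1(\Sigma)$, with lower central series $\pi=\pi^{(1)}\ge\pi^{(2)}\ge\cdots$. Let $J_k$ be the kernel of the action of $\Gamma_\Sigma$ on $\pi/\pi^{(k+1)}$. By Johnson \cite{Jo}, $J_2$ is generated by twists about separating curves. In particular it acts trivially on $H_1(UT\Sigma)$ and preserves every framing. The following is a case of a theorem of Klukowski \cite{Kl}.

\begin{lemma}\label{nilp}
In genus at least $3$, a subgroup $H\le\Gamma_\Sigma$ of finite index that contains $J_3$ is a congruence subgroup.
\end{lemma}

\begin{proof}
Let $\mathfrak a$ be the augmentation ideal. The group $\Gamma_\Sigma$ acts on the lattice $\ZZ[\pi]/\mathfrak a^4$ with kernel $J_3$. The kernel $\Gamma(n)$ of the action modulo $n$ is a congruence subgroup. The group $J_1$ acts unipotently, and groups of unipotent integer matrices have the congruence subgroup property. So $J_1\cap\Gamma(n)\le H$ for some $n$. By \cite{Me}, the image of $H\cap\Gamma(n)$ in $\Sp_{2g}(\ZZ)$ contains the level $n'$ subgroup for some multiple $n'$ of $n$. Then $\Gamma(n')\le(H\cap\Gamma(n))(J_1\cap\Gamma(n))\le H$.
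\end{proof}

\begin{lemma}[The framed character]\label{J3}
If $\Sigma$ is a sum of at least $5m$ standard handles, then $J_3\le D$.
\end{lemma}

\begin{proof}
By Proposition \ref{stab}(b) we may add standard handles freely. By (F1), every framed surface then occurs as a summand. By (F2), the stabilizer of the framing $\xi$ maps to the cyclic group $\ang t\le L$, which we write additively. Call this map $\theta$.

\emph{Step 1: separating twists.} Let $c$ bound a summand of genus $h\ge1$ and Arf invariant $e$. We claim that $24t=0$ and
\begin{equation}\label{theta}
\theta(T_c)=(2h(h-1)+12e)\,t .
\end{equation}
If $h\ge5$, then by (F1) and (F2) the value $\theta(T_c)$ depends only on $(h,e)$. The lantern relation, applied to this summand and two others of large genus, shows the same for all $h$. Denote the value by $F(h,e)$. For $x_1,x_2,x_3\in\ZZ_{\ge1}\times\ZZ/2$, the lantern relation reads
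\begin{equation}\label{lantern}
F(x_1+x_2+x_3)+\sum_iF(x_i)=\sum_{i<j}F(x_i+x_j).
\end{equation}
Now take admissible curves in an $A$ or $E$ configuration. The boundary twist of their neighborhood is a power of the product of their twists, with exponent $4h+2$ for $A_{2h}$, $12$ for $E_6$, and $15$ for $E_8$ \cite{Ma}. This gives the following values.
$$\begin{array}{c|cccccc}
&A_2&A_4&A_6&E_6&A_8&E_8\\\hline
(h,e)&(1,1)&(2,1)&(3,0)&(3,1)&(4,0)&(4,0)\\
F&12t&40t&84t&72t&144t&120t
\end{array}$$
The last two columns give $24t=0$. The difference $F_0$ of the two sides of \eqref{theta} then satisfies \eqref{lantern} and vanishes at $(1,1)$, $(2,1)$, $(3,0)$ and $(3,1)$. Applying \eqref{lantern} to $(1,0),(1,1),(1,1)$ gives $F_0(1,0)=F_0(2,0)$. Applying it to $(1,0),(1,0),(1,1)$ gives $2F_0(1,0)=F_0(2,0)$. So $F_0$ vanishes for $h\le2$, and then for all $h$ by \eqref{lantern}.

\emph{Step 2: the Johnson homomorphism.} Let $\Lambda=H_1(\Sigma)$. The second Johnson homomorphism $\tau_2:J_2\to\operatorname{Hom}(\Lambda,\Lambda^{\otimes3})$ has kernel $J_3$. Let $a_i,b_i$ be a symplectic basis of the homology $\Lambda_c$ of the summand bounded by $c$. Put $\omega=\sum(a_i\otimes b_i-b_i\otimes a_i)$, and let $x_c$ be the projection of $x$ to $\Lambda_c$. Since $T_c$ conjugates the loops of the summand by its boundary, we have, up to an overall sign,
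$$\tau_2(T_c)(x)=x_c\otimes\omega-\omega\otimes x_c .$$
Given an endomorphism $Q$ of $\Lambda$, contract the last two tensor factors using the form $B(x,y)=x\cdot Qy$, compose with $Q$, and take the trace. This defines a homomorphism $\lambda_Q:J_2\to\ZZ$ that vanishes on $J_3$. If $Q_c$ is the compression of $Q$ to $\Lambda_c$, the contraction of $\tau_2(T_c)(x)$ is $(\tr Q_c)x_c+Q_cx_c$. Hence
$$\lambda_Q(T_c)=(\tr Q_c)^2+\tr(Q_c^2).$$
In particular $\lambda_1(T_c)=4h^2+2h$.

Next choose $Q$ so that $B(x,y)-B(y,x)=x\cdot y$ and $B(x,x)\equiv q(x)\pmod2$. Then $Q+Q^*=1$, where $*$ is the symplectic adjoint. So $\tr Q_c=h$ and $\tr(Q_c^2)=h-\tr(Q_cQ_c^*)$. In terms of $2\times2$ blocks, $\tr(Q_cQ_c^*)=2\nu$ with $\nu=\sum_{i,j}\det Q_{ij}$. For $i\ne j$ we have $\det Q_{ij}=\det Q_{ji}$. Also
$$\det Q_{ii}=B(a_i,a_i)B(b_i,b_i)-B(a_i,b_i)B(b_i,a_i)\equiv q(a_i)q(b_i)\pmod 2 .$$
Thus $\nu\equiv e\pmod2$ and $\lambda_Q(T_c)=h^2+h-2\nu$.

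Comparing with \eqref{theta} gives $\theta=(2\lambda_1-6\lambda_Q)t$ on separating twists, and therefore on $J_2$. So $\theta$ vanishes on $J_3$.
\end{proof}

\begin{proposition}[Congruence]\label{cong}
If $\Sigma$ has genus $g\ge5m$, then every subgroup $H\le\Gamma_\Sigma$ of finite index that contains $D(\Phi)$ is a congruence subgroup.
\end{proposition}

\begin{proof}
Extend $\Phi$ to $\Sigma^+=\Sigma\bs\Sigma'\bs Y$, where $\Sigma'$ is a sum of $g$ standard handles and $Y$ is standard. By Proposition \ref{stab}(b), $L(\Sigma)=L(\Sigma^+)$. Let $H^+$ be the preimage in $K(\Sigma^+)$ of $(H\cap K)/D$. Then $H^+$ has finite index in $\Gamma_{\Sigma^+}$, and $H^+\cap\Gamma_\Sigma\le H$. Consider the action of $\Gamma_{\Sigma^+}$ on $\Omega=\Gamma_{\Sigma^+}/H^+$.

Let $P\cong\Pi_{\Sigma\bs\Sigma'}$ be the pushing group of $Y$. Let $H_1\le\Gamma_\Sigma$ consist of the elements that commute with $P$ as permutations of $\Omega$. Since $\Gamma_\Sigma$ fixes $\Pi_{\Sigma'}$, this is the kernel of the action of $\Gamma_\Sigma$ on a finite quotient of $\Pi_\Sigma\cong\pi\times\ang z$. It therefore contains the intersection of a congruence subgroup with the kernel of the action on $H_1(UT\Sigma;\ZZ/r)$, for some $r$. By Lemma \ref{nilp}, $H_1$ is a congruence subgroup. Elements of $H_1$ also commute with $T_b$. By Construction \ref{push}(c), they commute with all of $\Gamma_{\Sigma^+}$ as permutations of $\Omega$.

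Choose $\psi\in\Gamma_{\Sigma^+}$ taking the summand $\Sigma$ to $\Sigma'$, and let
$$H_2=\{f\in\Gamma_\Sigma:\psi f\psi^{-1}\in H^+\}.$$
This subgroup has finite index, and it contains $J_3$ by Lemma \ref{J3}. So it is a congruence subgroup. If $f\in H_1\cap H_2$, then $f$ acts on $\Omega$ in the same way as $\psi f\psi^{-1}$, which fixes the coset $H^+$. Hence $H_1\cap H_2\le H^+\cap\Gamma_\Sigma\le H$.
\end{proof}

\section{Subgroups of small index}\label{sec:proof}

We now prove Theorem \ref{main}. We first show that differences of twists have many fixed points (Proposition \ref{fixed}). We then find a pushing group with small orbits (Lemmas \ref{small} and \ref{image}), and finally apply Section \ref{sec:stab}.

Throughout, $\Sigma=\Sigma_g^1$ and $\Gamma=\Gamma_\Sigma$ acts on a set $\Omega$ with $|\Omega|\le M^g$, where
$$M\ge2,\qquad g\ge C\log_2M$$
and $C$ is a sufficiently large absolute constant. Every condition on the genus below follows from this inequality. We give $\Omega$ the uniform probability measure.

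\begin{proposition}[Fixed points]\label{fixed}
If $c,c'$ are disjoint curves with connected complement, then $\fix(T_cT_{c'}^{-1})\ge M^{-35}$.
\end{proposition}

\begin{proof}
Write $\Sigma=Y_1\bs\cdots\bs Y_g$, and let $\Gamma_{[i,j]}$ be the mapping class group of $Y_i\bs\cdots\bs Y_j$. For $x\in\Omega$ put
$$r_k(x)=\frac{|\Gamma_{[1,k]}x|}{|\Gamma_{[1,k-1]}x|},\qquad r'_k(x)=\frac{|\Gamma_{[k,g]}x|}{|\Gamma_{[k+1,g]}x|}.$$
These ratios are at least $1$, and $\prod_kr_kr'_k\le M^{2g}$. So for some $k$ with $g/3<k\le2g/3$, the mean of $\log(r_kr'_k)$ is at most $8\log M$. Then $r_k,r'_k\le M^{16}$ on at least half of $\Omega$.

Put $\Gamma_L=\Gamma_{[1,k-1]}$ and $\Gamma_R=\Gamma_{[k+1,g]}$. Apply Construction \ref{push} twice to $Y_k$, with disjoint bands: push $a$ around the handles on the left, and $b$ around those on the right. This gives groups $P_L\rtimes\Gamma_L$ and $P_R\rtimes\Gamma_R$, whose images lie in $\Gamma_{[1,k]}$ and $\Gamma_{[k,g]}$. The first commutes with $\Gamma_R$ and the second with $\Gamma_L$. Take
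$$p=T_{\gamma'}T_\gamma^{-1}T_a^{-1}\in P_L,\qquad p'=T_{\zeta'}T_\zeta^{-1}\in P_R,$$
where $\zeta$ lies on the right and $\zeta'$ is its band sum with $b$. Each of $p,p'$ has the form $(z^j\alpha)^{\pm1}$ with $\alpha$ simple and $|j|\le2$.

Suppose that $r_k(x),r'_k(x)\le M^{16}$. Then $\Gamma_Lx$ has density $d\ge M^{-16}$ in its $P_L\rtimes\Gamma_L$-orbit. Its indicator function $v$ on that orbit has $\|v\|^2=d$ and $\|v^\Pi\|\ge d$. By Proposition \ref{mix}(b), a proportion at least $d/2$ of the points of $\Gamma_Lx$ lie in
$$\mathcal E=\{y:py\in\Gamma_Ly\}.$$
Similarly, a proportion at least $M^{-16}/2$ of the points of $\Gamma_Rx$ lie in $\mathcal E'=\{y:p'y\in\Gamma_Ry\}$. The set $\mathcal E$ is $\Gamma_R$-invariant and $\mathcal E'$ is $\Gamma_L$-invariant. So the two events are independent on the orbit $\Gamma_L\Gamma_Rx$. It follows that $\mathcal E\cap\mathcal E'$ has measure at least $M^{-32}/8\ge M^{-35}$.

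A point of $\mathcal E\cap\mathcal E'$ is fixed by $fp$ and by $f'p'$, for some $f\in\Gamma_L$ and $f'\in\Gamma_R$. It is therefore fixed by
$$(fp)^{-1}(f'p')^{-1}(fp)(f'p')=p^{-1}p'^{-1}pp'=T_{p^{-1}(\zeta')}^{-1}T_{\zeta'} .$$
By Construction \ref{push}(b), the curves $\zeta'$ and $p^{-1}(\zeta')$ are disjoint. Their homology classes are independent, so their complement is connected. All such pairs of curves are equivalent under $\Gamma$.
\end{proof}

Now write $\Sigma=S\bs Y$, put $h=g-1$, and let $U=\Mod(Z)=P\rtimes\Gamma_S$ be as in Construction \ref{push}.

\begin{lemma}[Small orbits]\label{small}
There is a point $x\in\Omega$ such that the $P$-orbits of $x$ and $T_b^{-1}x$ each have at most $M^{39}$ points.
\end{lemma}

\begin{proof}
The element $T_{\gamma'}T_\gamma^{-1}\in P$ fixes a proportion at least $M^{-35}$ of $\Omega$. Let $\mathcal G$ be the union of the $U$-orbits in which it fixes a proportion at least $M^{-36}$. Then $\mathcal G$ has measure at least $M^{-36}$. By Corollary \ref{orbits}(a), the $P$-orbits in $\mathcal G$ have at most $8M^{36}\le M^{39}$ points.

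Next push $b$ around $S$, using a band inside $Z$. The indicator function of $\mathcal G$ is $\Gamma_S$-invariant and $M^{-72}>\rho^h$. So Proposition \ref{mix}(b) gives $y\in\mathcal G$ with $T_{\zeta'}^{-1}T_\zeta y\in\mathcal G$, where $\zeta\subset S$ and $\zeta'$ is its band sum with $b$.

The curve $\zeta'$ agrees with $b$ outside $Z$, and meets $Z$ in one arc joining the two boundary components. So $\zeta'=f(b)$ for some $f\in U$. Since $T_\zeta\in U$ as well, $x=f^{-1}T_\zeta y$ and $T_b^{-1}x$ both lie in $\mathcal G$.
\end{proof}

\begin{lemma}[Small image]\label{image}
If $|Px|\le M^{39}$, then $P$ acts on $Px$ through a group of order at most $M^{74}$.
\end{lemma}

\begin{proof}
Let $O=Ux$. For $y\in O$, let $N_y\le P$ be the kernel of the action on $Py$. Write $S=S_1\bs S_2$ as in Section \ref{sec:mix}, and take disjoint curves $c,c'\subset S_1$ with connected complement. Proposition \ref{fixed}, applied to $\Gamma_S$ with $M^2$ in place of $M$, shows that $f=T_cT_{c'}^{-1}$ fixes a proportion at least $M^{-70}$ of $O$. By Corollary \ref{orbits}(b), a proportion at least $M^{-71}$ of the points satisfy both $fy=y$ and $\Pi_{S_2}y=Py$.

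For such $y$, the element $f$ fixes $Py$ pointwise, because it commutes with $\Pi_{S_2}$. So $f(w)w^{-1}\in N_y$ for every $w\in P$. Choosing $w$ to cross $c$ once and miss $c'$ gives $\hat c\in N_y$.

Let $O'$ be the set of pairs $(y,wN_y)$ with $y\in O$ and $w\in P$. Let $P$ act by left multiplication on the second coordinate, and let $\Gamma_S$ act on both coordinates. Every $P$-orbit in $O'$ has $|P/N_x|$ points, and $\hat c$ fixes a proportion at least $M^{-71}$ of $O'$. Corollary \ref{orbits}(a) gives $|P/N_x|\le8M^{71}\le M^{74}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $c_0=1/C^2$, and let $H\le\Gamma$ have index $n\le2^{c_0g^2}$. If $g<C$ then $H=\Gamma$ and there is nothing to prove. Otherwise $\Omega=\Gamma/H$ and $M=\max(2,n^{1/g})$ satisfy the standing assumptions of this section.

\emph{The marking.} After conjugating $H$, we may assume that it is the stabilizer of the point $x$ of Lemma \ref{small}. Let $N$ be the kernel of the action of $P\cong\Pi_S$ on $Px\cup PT_b^{-1}x$, and let $G=\Pi_S/N$. By Lemma \ref{image}, $|G|\le M^{148}$. So, for large $C$, the genus is much larger than the constants $m$ attached to $G$ and to $G\times G$.

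Extend the quotient map $\Pi_S\to G$ to a marking $\Phi$ of $\Sigma$ by declaring $Y$ to be standard. The group $H$ contains $\Push(N)$ and $T_b\Push(N)T_b^{-1}$. By Propositions \ref{abelian} and \ref{recog},
$$[K(\Phi),K(\Phi)]\le D(\Phi)\le H .$$
By Proposition \ref{cong}, $H$ is a congruence subgroup. This proves (a) for $\Sigma_g^1$.

\emph{Closed surfaces.} The capping map $\Mod(\Sigma_g^1)\to\Mod(\Sigma_g)$ takes congruence subgroups to congruence subgroups. This is the Birman exact sequence for congruence completions; see \cite{Bo2}, where the case of a closed surface rests on \cite{HM}. A subgroup of $\Mod(\Sigma_g)$ is the image of its preimage, which has the same index. So (a) follows for $\Sigma_g$.

\emph{The upper inclusion in (b).} Among the surjective markings $\Phi$ with $D(\Phi)\le H$, choose one with $|G|$ minimal. Let $f\in H$ and $\Phi'=\Phi f$, so that $D(\Phi')\le H$ too. Apply Lemma \ref{handle} to the marking $(\Phi,\Phi')$ with values in $G\times G$. This gives a decomposition $\Sigma=S\bs Y$ with $Y$ standard for both markings. Let $N$ and $N'$ be their kernels on $\Pi_S$.

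By Lemma \ref{kernel}, $\Push(N)\le D(\Phi)$ and $\Push(N')\le D(\Phi')$. The twist $T_b$ normalizes both $D(\Phi)$ and $D(\Phi')$. So Proposition \ref{recog} applies to the marking with values in $\Pi_S/NN'$ for which $Y$ is standard. Minimality forces $N=NN'=N'$. Since $Y$ is standard for both markings, $\ker\Phi=\ker\Phi'$. Thus $H\le\widetilde K(\Phi)$.

\emph{The order of $G$.} By Lemma \ref{handle}, $\Sigma$ is the sum of a surface of genus $m$ and $g-m$ standard handles, and $\Phi$ is onto on the first summand. Pushing feet of these handles changes the values on their curves $b$ arbitrarily. So the orbit of $\Phi$ has at least $|G|^{g-m}$ elements. Since $|\Aut(G)|\le|G|^{\log_2|G|}$, we conclude that
$$n\ge[\Gamma:\widetilde K(\Phi)]\ge|G|^{g-m-\log_2|G|}\ge|G|^{g/2}.\qedhere$$
\end{proof}

\end{document}
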